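\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\GAP}{\mathsf{GAP}}
\newcommand{\RFN}{\beta_2\mathsf{RFN}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\last}{\operatorname{last}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cat}{{}^\frown}
\newcommand{\Kriz}{K\v{r}\'{\i}\v{z}}

\title[Infinite trees with gap condition]{Fra\"iss\'e's conjecture, infinite trees with gap condition and $\beta_2$-model reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

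\begin{document}

\begin{abstract}
Finite trees with ordinal labels are well-quasi-ordered under embeddings with gap condition, as conjectured by H.~Friedman and proved by \Kriz. We extend this to all infinite trees, which we show to be better-quasi-ordered. The result also contains Fra\"iss\'e's conjecture and the tree theorems of Nash-Williams and Laver. We then show that its countable case, a $\Pi^1_2$-statement, yields $\omega$-models for each instance of $\beta_2$-model reflection. It is thus unprovable from $\Delta^1_3$-comprehension and full bar induction. In particular, it does not follow from the classical minimal bad array lemma over $\mathsf{ATR}_0$. Our proof rests on a new principle for bad arrays.
\end{abstract}

\maketitle

\section{Introduction}

A quasi order is a well-quasi-order if every infinite sequence has an entry that lies below a later one. Laver~\cite{laver71} settled Fra\"iss\'e's conjecture by showing that the scattered linear orders have this property with respect to embeddability. He used the better-quasi-orders ($\mathsf{bqo}$s) that Nash-Williams~\cite{nw65} had introduced for his theorem on infinite trees. The main tool of this theory, the minimal bad array lemma, is equivalent to $\Pi^1_2$-comprehension over $\mathsf{ATR}_0$, by work of Freund, Pakhomov and Sold\`a~\cite{fps} (see~\cite{simpson09} for background on reverse mathematics).

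Prominent applications of the lemma have turned out to be much weaker. Montalb\'an~\cite{montalban} has derived Fra\"iss\'e's conjecture from $\Pi^1_1$-comprehension. Freund~\cite{freund-I} has lowered this bound to a principle of partial impredicativity in the sense of~\cite{suzuki-yokoyama,towsner}, which is analysed further in~\cite{fkm}. Chopra~\cite{chopra} has shown that $\mathsf{ATR}_0$ does not suffice. Nash-Williams' theorem on transfinite sequences is provable in $\mathsf{ATR}_0$, as shown by Pakhomov and Sold\`a~\cite{pakhomov-solda}.

A second source of strength is H.~Friedman's gap condition on finite trees~\cite{simpson85}, which is behind the independence result for the graph minor theorem~\cite{frs}. Friedman treated finitely many labels and conjectured that arbitrary ordinals can be admitted. This was proved by \Kriz~\cite{kriz} (see Gordeev~\cite{gordeev} for a variant). Even \Kriz's theorem follows from $\Pi^1_1$-transfinite recursion~\cite{freund-kf}, which is far below $\Pi^1_2$-comprehension.

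In this paper, we prove a common generalization of these theorems on orders and trees, and we show that it is out of reach for $\Pi^1_2$-comprehension. Our trees have a root, from which each vertex is reached by a unique finite path. Paths go from vertices to their children and include both ends. There may be infinite branches, and there is no bound on cardinality.

\begin{definition}\label{def:gap}
Let $Q$ be a quasi order. A $Q$-tree is a tree in which each vertex~$v$ comes with an ordinal $q(v)$, an element $l(v)\in Q$ and a scattered linear order on its children. A gap embedding of $S$ into $T$ is a function $\iota:S\to T$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item We have $l(v)\leq_Q l(\iota(v))$ for all $v\in S$.
\item For each $v\in S$, there is a strictly increasing map $w\mapsto w'$ from the children of $v$ to those of $\iota(v)$ such that a path leads from $w'$ to $\iota(w)$.
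\item For each $w\in S$, all vertices $u$ on the path from $w'$ to $\iota(w)$ satisfy $q(w)\leq q(u)$. Here $w'$ is the root of $T$ when $w$ is the root of $S$.
\end{enumerate}
\end{definition}

If $q(w)$ is viewed as a label on the edge that enters $w$, then (iii) says that each edge is sent to a path with labels that are at least as large. Gap embeddings compose, so that they induce a quasi order. The following is our first main result.

\begin{theorem}\label{thm:trees}
If $Q$ is $\mathsf{bqo}$, then the $Q$-trees are $\mathsf{bqo}$ under gap embeddability.
\end{theorem}

For trees of height one and constant $q$, this is Laver's theorem on scattered orders, which entails Fra\"iss\'e's conjecture. For arbitrary trees and constant $q$, it yields the theorem of Nash-Williams and its labelled version due to Laver~\cite{laver78}. For finite trees, it yields Friedman's conjecture. The closest earlier result is an infinitary version of Friedman's theorem with finitely many labels, which Thomas~\cite{thomas} proved in order to well-quasi-order the infinite graphs without a given finite planar minor. A gap condition on infinite trees has also been studied by Ogawa~\cite{ogawa}. We know of no previous proof for infinite trees with arbitrary ordinal labels.

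To measure logical strength, we isolate a special case of complexity $\Pi^1_2$. Recall that a coded $\omega$-model is a $\beta_2$-model if it is correct about all $\Sigma^1_2$-statements with parameters from the model.

\begin{definition}
Let $\GAP$ be the following statement: in any infinite sequence of countable trees with labels $q(v)\leq\omega$ and colours $l(v)$ from a fixed finite antichain, some tree has a gap embedding into a later one. Here children are not ordered, and the maps in (ii) only need to be injective.

For a formula $\varphi(Y)$ of second-order arithmetic with no other free variables, $\RFN(\varphi)$ asserts that each $Y$ with $\varphi(Y)$ lies in a coded $\beta_2$-model of $\varphi(Y)$. The theory $\RFN_0$ consists of $\ACA$ and all statements $\RFN(\varphi)$.
\end{definition}

Theorem~\ref{thm:trees} entails $\GAP$, as finite orders are $\mathsf{bqo}$ and children can be well-ordered. Our second main result holds for each formula $\varphi$.

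\begin{theorem}[$\ACA$]\label{thm:strength}
If $\GAP$ holds, then every set is contained in a coded $\omega$-model of $\ACA+\RFN(\varphi)$.
\end{theorem}

The theory $\RFN_0$ proves $\Sigma^1_3$-dependent choice, hence $\Delta^1_3$-comprehension, as well as the scheme $\Pi^1_\infty\text{-}\mathsf{TI}$ of transfinite or bar induction (see Sections~VII.6, VII.7 and VIII.5 of~\cite{simpson09}). We will obtain the following.

\begin{corollary}\label{cor:unprovable}
All $\Pi^1_2$-theorems of $\RFN_0$ are provable in $\ACA+\GAP$. The statement $\GAP$ is unprovable in $\RFN_0$ and hence in $\Delta^1_3\text{-}\mathsf{CA}_0+\Pi^1_\infty\text{-}\mathsf{TI}$.
\end{corollary}

In view of~\cite{fps}, a proof of Theorem~\ref{thm:trees} must go beyond the minimal bad array lemma. Section~\ref{sect:arrays} provides a suitable principle, from which the theorem is derived in Section~\ref{sect:trees}. In Section~\ref{sect:chains}, we use $\GAP$ to find sequences that cannot be distinguished from their tails, in the spirit of the cofinite Ramsey theorem from~\cite{freund-I}. Section~\ref{sect:models} turns these sequences into $\omega$-models. No ordinal analysis is needed.

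\section{Bad arrays under the gap condition}\label{sect:arrays}

This section establishes a counterpart of \Kriz's minimality principle~\cite{kriz} for arrays rather than sequences. Here and in the next section, we work in $\mathsf{ZFC}$.

Write $[A]^\omega$ for the space of infinite subsets of an infinite $A\subseteq\mathbb N$, with the usual topology, and put $X^-=X\setminus\{\min X\}$. An array on $A$ is a locally constant function with domain $[A]^\omega$. Given a binary relation $\leq$ on its values, an array $f$ is bad if we have $f(X)\not\leq f(X^-)$ for all $X$. A quasi order is $\mathsf{bqo}$ if it admits no bad array. By the clopen Ramsey theorem, any array with finitely many values is constant on some set $[B]^\omega$.

\begin{definition}
A gap system consists of a set $V$, a function $q$ from $V$ to the ordinals, and binary relations $\to$ and $\leq$ on $V$. We require that there is no infinite sequence $v_0\to v_1\to\ldots$ and that we have
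\begin{equation*}
v\to v'\text{ and }w\leq v'\text{ and }q(w)\leq q(v)\quad\Longrightarrow\quad w\leq v.
\end{equation*}
For an ordinal $\theta$, we write $u\leadsto_\theta v$ if there is a path $u=v_0\to\ldots\to v_n=v$ with $n\geq0$ and $\theta\leq q(v_i)$ for all $i<n$. If we also have $q(v)<\theta$, then $v$ is called a $\theta$-exit of~$u$.
\end{definition}

Note that $\leq$ need not be transitive. Fix an ordinal-valued function $\rk$ that decreases along $\to$. For $\theta\leq\eta$, it is clear that $u\leadsto_\theta v\leadsto_\eta w$ entails $u\leadsto_\theta w$. Induction along a path gives
\begin{equation}\label{eq:gap}
u\leadsto_\theta v\text{ and }w\leq v\text{ and }q(w)\leq\theta\quad\Longrightarrow\quad w\leq u.
\end{equation}

\begin{theorem}\label{thm:principle}
Let $f$ be a bad array on $A$ with values in a gap system. There is a bad array $g$ on some $B\subseteq A$, with $f(X)\leadsto_0g(X)$ for all $X\in[B]^\omega$, such that no bad array $h$ on any $C\subseteq B$ satisfies $g(X)\to h(X)$ for all $X\in[C]^\omega$.
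\end{theorem}

The classical proofs for constant $q$ glue infinitely many arrays together. In doing so, they compare $f(X)$ with elements that are reached from $f(X^-)$. In our setting, badness can be lost when the path to such an element passes a small label. So we need to keep control of exits.

For the rest of the section, assume that the theorem fails for $f$. We derive a contradiction in a forcing extension by $([A]^\omega,\subseteq^*)$. This forcing is $\sigma$-closed. It thus adds no new arrays with values in the ground model, as an array is determined by countably many values on basic open sets. The generic filter generates a selective ultrafilter $U\ni A$. We write `almost all' to refer to a set in $U$. Selectivity has the following two consequences, for which we refer to~\cite{mathias} and~\cite{grigorieff}, respectively.
\begin{enumerate}[label=(U\arabic*)]
\item An array with finitely many values on a set in $U$ is constant on $[B]^\omega$ for some $B\in U$.
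\item Assume that $d_0<d_1<\ldots$ are chosen recursively, possibly along with other objects, and that almost all numbers are admissible at each step. Then the choices can be made so that we get $\{d_n\mid n\in\mathbb N\}\in U$.
\end{enumerate}

A $U$-array is an array on a set in $U$. Given $U$-arrays $a,b,\ldots$ and a relation $R$ between their values, we write $R(a,b,\ldots)$ if there is a $B\in U$ with $R(a(X),b(X),\ldots)$ for all $X\in[B]^\omega$. This convention commutes with Boolean operations, due to (U1). In particular, (\ref{eq:gap}) remains valid when $u,v,w$ and $\theta$ are $U$-arrays. Equality of $U$-arrays is understood in the same way.

For almost all $d$, we get a $U$-array $a_d$ by setting $a_d(Y)=a(\{d\}\cup Y)$ for $d<\min Y$. We have
\begin{equation}\label{eq:fubini}
R(a,b,\ldots)\quad\Longleftrightarrow\quad R(a_d,b_d,\ldots)\text{ for almost all }d.
\end{equation}
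Here the forward direction is immediate, and the converse follows by considering $\neg R$. This will often be used tacitly. Conversely, suppose that $U$-arrays $a^d$ are given for almost all $d$. By (U2), the equation $a(X)=a^{\min X}(X^-)$ defines a $U$-array. It satisfies $a_d=a^d$ for almost all $d$ and will be called the limit of the $a^d$.

A $U$-array $a$ is called bad if it is bad on some set in $U$. By (\ref{eq:fubini}), this means that $a_d\not\leq a$ holds for almost all $d$. We have
\begin{equation}\label{eq:child}
\text{each bad $a$ with $f\leadsto_0a$ admits a bad $b$ with $a\to b$.}
\end{equation}
Indeed, no restriction of $a$ validates Theorem~\ref{thm:principle}. Hence the domains of suitable arrays $b$ are dense below a set in $U$, and one of them lies in $U$ by genericity.

\begin{lemma}\label{lem:descent}
Any non-empty set $\mathcal C$ of ordinal-valued $U$-arrays contains an $\alpha$ such that almost all $d$ satisfy $\alpha_d\leq\beta$ for every $\beta\in\mathcal C$. In particular, any ordinal-valued $\theta$ satisfies $\theta_d\leq\theta$ for almost all $d$.
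\end{lemma}
\begin{proof}
If not, we can recursively choose $\alpha^n\in\mathcal C$, numbers $d_0<d_1<\ldots$ and sets $B_0\supseteq B_1\supseteq\ldots$ in $U$ with $d_n<\min B_n$ and $d_{n+1}\in B_n$, such that we have $\alpha^{n+1}(Y)<\alpha^n(\{d_n\}\cup Y)$ for all $Y\in[B_n]^\omega$. But then the ordinals $\alpha^n(\{d_m\mid m\geq n\})$ descend. For the last claim, take $\mathcal C=\{\theta\}$.
\end{proof}

In the following, a pair $(u,\theta)$ always consists of $U$-arrays with values in $V$ and in the ordinals, respectively, such that we have $\theta\leq q(u)$. We write $(u,\theta)\preceq(v,\eta)$ if we have $u\leadsto_\theta v$ and $\theta\leq\eta$. This is a quasi order. The relation $\preceq$, the operation $p\mapsto p_d$ and limits are extended to sequences of pairs of a given finite length, entry by entry. For such a sequence $p$, let $\hd(p)$ be the first component of the first pair, and let $\last(p)$ be the last pair.

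\begin{definition}
Positions are defined by recursion on their length. A position of length one is a pair $(a,\theta)$ such that $a$ is bad while no $\theta$-exit of $a$ is bad. If $p$ is a position with first pair $(v,\eta)$, then $(u,\theta)\cat p$ is a position when we have $q(u)\leq\eta$ and $u\not\leq v$ as well as
\begin{equation*}
e\leq\hd(p')\quad\text{for every $\theta$-exit $e$ of $u$ and every position $p'\succeq p$.}
\end{equation*}
A position $p$ is regular if almost all $d$ admit a pair $t\succeq\last(p)$ such that $p_d\cat t$ is a position.
\end{definition}

The next facts are immediate. For part~(b), use (\ref{eq:gap}) and induction on the length of $p$.

\begin{lemma}\label{lem:basic}
(a) If $(a,\theta)$ is a position and $b$ is bad with $a\leadsto_\theta b$, then $(b,\theta)$ is a position.

(b) If $p\cat r$ and $r'\succeq r$ are positions, then so is $p\cat r'$.
\end{lemma}

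We first find regular positions of length one.

\begin{lemma}\label{lem:one}
Any position $(a,\theta)$ admits a regular position $(c,\theta)\succeq(a,\theta)$.
\end{lemma}
\begin{proof}
Write $\mathcal B(u)$ for the set of bad $b$ with $u\leadsto_\theta b$. We claim that there is an $a'\in\mathcal B(a)$ such that almost all $d$ satisfy
\begin{equation}\label{eq:safe}
e\leq b\quad\text{for every $\theta_d$-exit $e$ of $a'_d$ and every $b\in\mathcal B(a')$.}
\end{equation}
Otherwise, we can start with $a^0=a$ and recursively choose $d_n$ together with a $\theta_{d_n}$-exit $e^n$ of $a^n_{d_n}$ and an $a^{n+1}\in\mathcal B(a^n)$ with $e^n\not\leq a^{n+1}$. We also demand that $d=d_n$ satisfies $\theta_d\leq\theta$ and $a^m_d\leadsto_{\theta_d}a^n_d$ for $m\leq n$. Almost all numbers are admissible, so that (U2) allows us to assume $\{d_n\mid n\in\mathbb N\}\in U$. The limit $e$ of the family $d_n\mapsto e^n$ is then a $\theta$-exit of each $a^m$. From $q(e^n)<\theta$ and $e^n\not\leq a^{n+1}$ we get $e^n\not\leq e$, by (\ref{eq:gap}). So $e$ is a bad $\theta$-exit of $a$, which is impossible.

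Now apply Lemma~\ref{lem:descent} to $\{q(b)\mid b\in\mathcal B(a')\}$. It gives a $c\in\mathcal B(a')$ such that almost all $d$ satisfy $q(c_d)\leq q(b)$ for every $b\in\mathcal B(a')$. For such a $d$, put $\eta=\max\{\theta,q(c_d)\}$. Then $\eta\leq q(b)$ holds for all $b\in\mathcal B(a')$, so that $(c,\eta)\succeq(c,\theta)$ is a position. For almost all $d$, we also have $c_d\not\leq c$ and $a'_d\leadsto_{\theta_d}c_d$. By the latter, all $\theta_d$-exits of $c_d$ are covered by~(\ref{eq:safe}). Hence $(c_d,\theta_d)\cat(c,\eta)$ is a position.
\end{proof}

Regularity allows us to pass from length $k$ to length $k+1$. Part~(b) of the next result goes in the other direction. The two parts are proved together.

\begin{proposition}\label{prop:glue}
The following holds for each position $p$ of length $k\geq1$.

(a) There is a regular position $p'\succeq p$.

(b) Let $\mathcal D_d$ be sets of positions of length $k+1$, for $d\in\mathbb N$. Assume that each position $p'\succeq p$ admits a position $p''\succeq p'$ such that
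\begin{equation}\label{eq:dense}
\text{for almost all $d$, there is an $r\in\mathcal D_d$ with $p''_d\cat\last(p'')\preceq r$.}
\end{equation}
Then there is a position $s\succeq p$ such that almost all $d$ admit a pair $t\preceq\last(s)$ with $s_d\cat t\in\mathcal D_d$.
\end{proposition}
\begin{proof}
Part~(a) for $k=1$ is the previous lemma. We show that (b) for $k$ follows from (a) for all smaller lengths, and that (a) for $k+1$ follows from both parts for $k$.

To prove (b), we choose positions $p\preceq p^0\preceq p^1\preceq\ldots$ that validate (\ref{eq:dense}) at the place of $p''$, as well as numbers $d_n$ and positions $s^n\cat t^n\in\mathcal D_{d_n}$ with
\begin{equation*}
p^n_{d_n}\preceq s^n\qquad\text{and}\qquad\last(p^n)\preceq t^n\preceq\last(p^{n+1}).
\end{equation*}
To obtain $p^{n+1}$, replace the last pair of $p^n$ by $t^n$, which gives a position by Lemma~\ref{lem:basic}, and then invoke the assumption. We also demand that $d=d_n$ satisfies $p_d\preceq p^n_d$ and $t^m_d\preceq\last(p^n)_d$ for $m<n$. By (U2), we may assume $\{d_n\mid n\in\mathbb N\}\in U$. Let $s$ be the limit of $d_n\mapsto s^n$. Our demands ensure $p\preceq s$ and $t^m\preceq\last(s)$ for all $m$. It remains to show that $s$ is a position. We do this by induction over its final segments.

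Write $\last(s)=(a,\theta)$ and $t^n=(b^n,\eta^n)$. For almost all $d=d_n$, we have a position $(a_d,\theta_d)\cat t^n$. In view of $b^n\leadsto_{\eta^n}a$, we get $a_d\not\leq a$ by (\ref{eq:gap}). So $a$ is bad. Suppose that $e$ is a bad $\theta$-exit of $a$. By Lemma~\ref{lem:basic}, each $(e,\eta^n)\succeq t^n$ is a position. For almost all $d=d_n$, we know that $e_d$ is a $\theta_d$-exit of $a_d$, which forces $e_d\leq e$. This contradicts the badness of $e$.

Next, consider a final segment $(u,\theta)\cat r$ of $s$, where $r$ is a position with first pair $(v,\eta)$. We get $q(u)\leq\eta$ and $u\not\leq v$ from (\ref{eq:fubini}). Let $e$ be a $\theta$-exit of $u$, and let $r'\succeq r$ be a position. As $r$ has length below $k$, there is a regular $r''\succeq r'$. For almost all $d=d_n$, we thus have a position $r''_d\cat t$ with $t\succeq\last(r'')\succeq t^n$ and $r''_d\succeq r_d$. Since $(u_d,\theta_d)\cat r_d\cat t^n$ is a position, we can infer $e_d\leq\hd(r'')_d$. This shows $e\leq\hd(r'')$. Given $q(e)<\theta\leq\eta$, we obtain $e\leq\hd(r')$ by (\ref{eq:gap}), as required.

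To prove (a) for $k+1$, write $p=(u,\theta)\cat r$. Let $\mathcal D_d$ consist of the positions $r^*$ of length $k+1$ such that some $\theta_d$-exit $e^d$ of $u_d$ satisfies $e^d\not\leq\hd(r^*)$. The conclusion of (b) fails for $r$ and these sets. Otherwise we would get a position $s\succeq r$ and, as a limit of exits $e^d$, a $\theta$-exit $e$ of $u$ with $e\not\leq\hd(s)$. Hence there is a position $r'\succeq r$ such that (\ref{eq:dense}) fails for all positions above it. Pick a regular $r''\succeq r'$. For almost all $d$, we have a position $r''_d\cat t$ with $t\succeq\last(r'')$, and no element of $\mathcal D_d$ lies above it. So $(u_d,\theta_d)\cat r''_d\cat t$ is a position for almost all $d$. This shows that the position $(u,\theta)\cat r''$ is regular.
\end{proof}

We can now derive the desired contradiction.

\begin{proof}[Proof of Theorem~\ref{thm:principle}]
For a position $p$, put $\rho(p)=\rk(\hd(p))$. Note that $p\preceq p'$ entails $\rho(p')\leq\rho(p)$. Call $p$ stuck if no position $p'\succeq p$ satisfies $\rho(p')<\rho(p)$. Call $p$ alive if no position $p'\succeq p$ is stuck. The position $(f,0)$ is alive, by (\ref{eq:child}) and Lemma~\ref{lem:basic}(a).

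By Lemma~\ref{lem:descent}, there is an alive position $p$ such that almost all $d$ satisfy $\rho(p)_d\leq\rho(p^*)$ for every alive position $p^*$ of any length. Let $k$ be the length of $p$, and pick a position $r\succeq p$ with $\rho(r)<\rho(p)$. Let each $\mathcal D_d$ be the set of stuck positions of length $k+1$. If $p''\succeq r$ is regular, then almost all $d$ admit a position $p''_d\cat t$ with $t\succeq\last(p'')$ and $\rho(p''_d\cat t)<\rho(p)_d$. Such a position is not alive, so that (\ref{eq:dense}) holds.

Proposition~\ref{prop:glue} now yields a position $s\succeq r$ and, for almost all $d$, pairs $t^d\preceq\last(s)$ such that $s_d\cat t^d$ is stuck. Since $p$ is alive, there is a position $s'\succeq s$ with $\rho(s')<\rho(s)$. We may take $s'$ to be regular. For almost all $d$, we then get a position $s'_d\cat t\succeq s_d\cat t^d$ with $\rho(s')_d<\rho(s)_d$. So $s_d\cat t^d$ is not stuck after all.
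\end{proof}

\section{Infinite trees with gap condition}\label{sect:trees}

In this section, we deduce Theorem~\ref{thm:trees}. We need Laver's theorem in a form that traces a bad array back to its labels. Such forms are known for quasi orders (cf.~\cite{ems,laver71,nw68}). As our relation may fail to be transitive, we include the short proof.

Let $\leq$ be any binary relation on a set $V$. For linear orders $K,L$ with labels from $V$, write $K\leq L$ if there is a strictly increasing map from $K$ to $L$ that sends a point with label $v$ to a point with a label $v'$ such that $v\leq v'$ holds.

\begin{lemma}\label{lem:laver}
Let $F$ be a bad array on $A$ whose values are scattered orders with labels from $V$. There is a bad array $h$ on some $C\subseteq A$ such that $h(X)\in V$ is a label of $F(X)$ for each $X\in[C]^\omega$.
\end{lemma}
\begin{proof}
First assume that all $F(X)$ are well orders. Their initial segments form a gap system with $q=0$, where $K\to L$ means that $L$ is a proper initial segment of $K$. Take $g$ as in Theorem~\ref{thm:principle}. There is a least $i(X)\in g(X)$ such that the segment up to and including $i(X)$ does not embed into $g(X^-)$. Otherwise, the pointwise least embeddings of these segments would combine to give $g(X)\leq g(X^-)$. Let $g'(X)$ be the segment strictly below $i(X)$. No restriction of $g'$ is bad. So the clopen Ramsey theorem gives a set $C$ with $g'(X)\leq g'(X^-)$ for all $X\in[C]^\omega$. Let $h(X)$ be the label of $i(X)$. If we had $h(X)\leq h(X^-)$, we could extend the embedding by $i(X)\mapsto i(X^-)$, against the choice of $i(X)$. The case of reversed well orders is symmetric.

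In general, we use Hausdorff's theorem: the non-empty scattered orders are generated from singletons by sums along well orders and reversed well orders. Fix such a construction for each $F(X)$. The intervals that occur form a gap system with $q=0$, where $\to$ leads from a sum to its summands. Take $g$ as in Theorem~\ref{thm:principle}. After shrinking the domain, all $g(X)$ are singletons, or all are sums along well orders, or all are sums along reversed well orders. In the last two cases, we view the summands as labels on the index order. The first paragraph then gives a bad array of summands, against the choice of $g$. So all $g(X)$ are singletons, and their labels form the required array.
\end{proof}

Since our trees may have infinite branches, they do not form a gap system as they stand. This is remedied by ordinal approximations to embeddability.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
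Suppose that $F$ is a bad array of $Q$-trees. Let $W$ be the disjoint union of the trees in its range. By recursion on $\xi$, we declare that $u\leq_\xi v$ holds for $u,v\in W$ if there is a path from $v$ to a vertex $v'$ with the following properties:
\begin{itemize}
\item all ordinal labels on the path are at least $q(u)$, and we have $l(u)\leq_Ql(v')$,
\item for each $\zeta<\xi$, there is a strictly increasing map $w\mapsto w'$ from the children of $u$ to those of $v'$ with $w\leq_\zeta w'$.
\end{itemize}
These relations decrease as $\xi$ grows, so that $\leq_\lambda$ and $\leq_{\lambda+1}$ coincide for some $\lambda$. If the roots of two trees are related by $\leq_\lambda$, we get a gap embedding by recursion on the distance from the root.

Consider $V=W\times(\lambda+1)$ with $q(u,\xi)=q(u)$ and
\begin{align*}
(u,\xi)\to(v,\zeta)\quad&\Longleftrightarrow\quad v\text{ is a child of }u\text{ and }\zeta<\xi,\\
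(u,\xi)\leq(v,\zeta)\quad&\Longleftrightarrow\quad u\leq_\xi v.
\end{align*}
This is a gap system, since the path in the definition of $u\leq_\xi v$ can be prolonged by a parent with label at least $q(u)$. We get a bad array by pairing the root of $F(X)$ with $\lambda$. Let $g(X)=(u(X),\xi(X))$ be as in Theorem~\ref{thm:principle}. Both $Q$ and the ordinals are $\mathsf{bqo}$. After shrinking the domain, we thus have $q(u(X))\leq q(u(X^-))$ and $l(u(X))\leq_Ql(u(X^-))$ for all $X$.

As $g$ is bad, the second condition above must fail for $u=u(X)$ and $v'=u(X^-)$, at some least $\zeta(X)<\xi(X)$. Let $L(X)$ be the order of children of $u(X)$, where $w$ is labelled by $(w,\zeta(X))\in V$. Then $L$ is a bad array. Lemma~\ref{lem:laver} gives a bad array $h$ with $g(X)\to h(X)$, against the choice of $g$.
\end{proof}

\section{From embeddings to chains}\label{sect:chains}

In this section, we extract a combinatorial principle from $\GAP$. From now on, we work in $\ACA$. Results about arithmetical functions and properties are schemes, and the defining formulas may have set parameters.

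Let $\rhd$ be a binary relation on a set $V\subseteq\mathbb N$. A chain is an infinite sequence $c$ with $c_i\rhd c_{i+1}$ for all $i$. Finite chains are non-empty finite sequences with the same property. We call $\rhd$ finitary if only finitely many finite chains end in any given element. Write $c[m]=(c_0,\ldots,c_{m-1})$. The tails of $c$ are the chains $c^{-i}=(c_i,c_{i+1},\ldots)$, and we put $c^-=c^{-1}$. By $\sqsubseteq$ we denote the initial segment relation.

The trees in the next lemma have colours but no ordinal labels. Embeddings are as in the statement $\GAP$, with constant $q$.

\begin{lemma}[$\ACA$]\label{lem:ports}
Let $\rhd$ be finitary, and let $F$ be an arithmetical function from chains to numbers. There are trees $S(x)$ for $x\in V$, with a common finite set of colours, such that the following holds. The vertices of one colour, called ports, are leaves and carry numbers. If we have $x\rhd y$ and $\iota$ embeds $S(x)$ into $S(y)$, then there is a chain $c=(x,y,\ldots)$ such that $\iota$ maps some port with number $F(c)$ to a port with number $F(c^-)$.
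\end{lemma}
\begin{proof}
We begin with a construction for a function $E$ with $\Sigma^0_2$-graph. Write $E(c)=j$ as $\exists i\forall m\,\theta(i,j,c[m])$. For a finite chain $s$, consider the least $\langle i,j\rangle$ that is not refuted by any $s[m]$ with $m\leq|s|$, and put $E_s=j$ (or $E_s=0$ if there is none). Then $E_{c[m]}=E(c)$ holds for large $m$.

Given trees $R(j)$ for $j\in\mathbb N$, we define $R^E(x)$ as follows. For each finite chain $s$ that starts with $x$, it has vertices $a_s$ and $b_s$, for which we use two new colours. The root is $a_{(x)}$. The children of $a_s$ are $b_s$ and the root of a copy of $R(E_s)$. The children of $b_s$ are the vertices $a_{s\cat z}$.

Let $\iota$ embed $R^E(x)$ into $R^E(y)$ for $x\rhd y$. We show that it maps a copy of $R(E(c))$ into a copy of $R(E(c^-))$, for some chain $c=(x,y,\ldots)$. Write $\iota(a_s)=a_{\pi(s)}$. Due to its colour, $\iota(b_s)$ lies in the subtree at $b_{\pi(s)}$. Hence the copy of $R(E_s)$ at $a_s$ is mapped into the copy of $R(E_{\pi(s)})$ at $a_{\pi(s)}$. Also, $\pi(s\cat z)$ is a proper extension of $\pi(s)$, so that we have $|\pi(s)|\geq|s|$. As each $\pi(s)$ starts with $y$, the recursion
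\begin{equation*}
c[1]=(x),\qquad c[m+1]=x\cat\bigl(\pi(c[m])[m]\bigr)
\end{equation*}
defines a chain. The union of the sequences $\pi(c[m])$ is $c^-$. So it suffices to consider $s=c[m]$ for large $m$.

We now argue by external induction on $n\geq2$ such that the graph of $F$ is $\Sigma^0_n$. For $n=2$, take $S=R^F$, where $R(j)$ is a single port with number $j$.

Assume that the graph is $\Sigma^0_{n+1}$. Write the Turing jump of $c$, relative to the parameters, as $\{e\mid c\in O_e\}$. Here $O_e$ is a set of finite sequences that is closed under extensions, and $c\in O_e$ means that some $c[m]$ lies in it. A query for $x$ is a pair $(r,e)$ such that $r\cat x$ is a finite chain and we have $e\leq|r|$. Each $x$ has finitely many queries. For finite chains $s$ and $t$, let $s\rhd't$ mean that we have $s_0\rhd t_0$ and $s\sqsubseteq s_0\cat t$ as well as
\begin{equation*}
r\cat s_0\cat t\in O_e\ \Longrightarrow\ r\cat s\in O_e\qquad\text{for all queries $(r,e)$ for $s_0$.}
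\end{equation*}
The relation $\rhd'$ is again finitary. Any $\rhd'$-chain $(s^0,s^1,\ldots)$ projects to a $\rhd$-chain $c$ with $c_i=s^i_0$, and we have $s^i\sqsubseteq c^{-i}$. Since $(c[i],e)$ is a query for $c_i$ when we have $e\leq i$, a downward induction shows that $c\in O_e$ is equivalent to $c[e]\cat s^e\in O_e$. So the $\rhd'$-chain computes the jump of $c$ in a uniform way. It follows that $(s^0,s^1,\ldots)\mapsto F(c)$ has a $\Sigma^0_n$-graph. Let $R(s)$ be the trees that the induction hypothesis provides for this function and for $\rhd'$. When $j$ does not code a finite chain, let $R(j)$ be a single port.

For a chain $c$, let $E(c)$ be the shortest finite chain $s\sqsubseteq c$ such that $r\cat c\in O_e$ entails $r\cat s\in O_e$ for all queries $(r,e)$ for $c_0$. The graph of $E$ is $\Sigma^0_2$. If $(r,e)$ is a query for $c_0$, then $(r\cat c_0,e)$ is one for $c_1$. This yields $E(c)\sqsubseteq c_0\cat E(c^-)$ and then $E(c)\rhd'E(c^-)$.

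Put $S=R^E$. For $x\rhd y$, an embedding of $S(x)$ into $S(y)$ restricts to an embedding of $R(E(c))$ into $R(E(c^-))$ for some $c=(x,y,\ldots)$. The induction hypothesis yields a $\rhd'$-chain that starts with $E(c),E(c^-)$. Its projection is as required.
\end{proof}

The following is our only use of $\GAP$. Colourings by the parity of a distance, as in the proof, are familiar from the study of the shift graph (see~\cite{tv} and the references there).

\begin{proposition}[$\ACA+\GAP$]\label{prop:chains}
Consider a finitary relation $\rhd$ and a further relation $\to$ on $V$, as well as functions $q,\rk:V\to\mathbb N$. Assume the following:
\begin{enumerate}[label=(\alph*)]
\item There are $x^0,x^1,\ldots$ with $x^i\rhd x^j$ for all $i<j$.
\item From $x\to x'$ we get $\rk(x')<\rk(x)$.
\item From $x\rhd y$ and $y\to y'$ with $q(x)\leq q(y')$ we get $x\rhd y'$.
\end{enumerate}
Let $P_1,\ldots,P_n$ be arithmetical properties of chains. Let $\nu$ be an arithmetical partial function on chains, with $c_0\to\nu(c)$ whenever $\nu(c)$ is defined. Then there is a chain $c$ such that each $P_j$ has the same truth value on all tails of $c$, and such that $\nu(c)\rhd\nu(c^-)$ fails if both values are defined.
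\end{proposition}
\begin{proof}
For each $j$, record the truth value of $P_j(c)$ and the parity of the least $i$ for which $P_j(c^{-i})$ has the other truth value, with a special symbol if there is no such $i$. Let $\gamma(c)$ be the list of these data. It has finitely many possible values. If $\gamma(c)=\gamma(c^-)$ holds, each $P_j$ is constant on the tails of $c$.

Apply Lemma~\ref{lem:ports} to $F(c)=\langle\gamma(c),\nu(c)\rangle$, with a dummy entry when $\nu(c)$ is undefined. We may assume that the number of each port has the form $\langle g,x'\rangle$ for a possible value $g$ of $\gamma$. The tree $T(x)$ has a root with label $q(x)$ and a new colour. Its only child is the root of a copy of $S(x)$, in which all vertices get label $\omega$. The colour of a port with number $\langle g,x'\rangle$ is refined by $g$. If we have $x\to x'$, this port gets the root of a copy of $T(x')$ as its only child. Formally, the vertices of $T(x)$ are finite sequences, so that the family of these trees exists in $\ACA$.

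By $\GAP$, there is a gap embedding $\iota$ of $T(x^i)$ into $T(x^j)$ for some $i<j$. Call a vertex critical if it is the root of a copy of some $T(x)$ and its image is the root of a copy of some $T(y)$ with $x\rhd y$.

Suppose that $w$ is the root of a copy of $T(x)$, and that the vertex $w'$ from Definition~\ref{def:gap} is the root of a copy of $T(y)$ with $x\rhd y$. Then $w$ is critical. Indeed, $\iota(w)$ is a root due to its colour. The roots on the path from $w'$ to $\iota(w)$ correspond to a sequence $y\to y'\to\ldots$ with labels at least $q(x)$, so that we can conclude by~(c). In particular, the root of $T(x^i)$ is critical.

Pick a critical vertex, with associated $x\rhd y$, such that $\rk(x)$ is minimal. The adjacent copy of $S(x)$ is mapped into the copy of $S(y)$ next to its image, because a path with all labels $\omega$ cannot pass a root. Lemma~\ref{lem:ports} yields a chain $c=(x,y,\ldots)$ and a port with number $F(c)$ that is mapped to a port with number $F(c^-)$. The colours ensure $\gamma(c)=\gamma(c^-)$. If we had $\nu(c)\rhd\nu(c^-)$, the child of the first port would be critical, by the previous paragraph. In view of $\rk(\nu(c))<\rk(x)$, this is excluded.
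\end{proof}

\section{Models of $\beta_2$-model reflection}\label{sect:models}

In this section, we prove Theorem~\ref{thm:strength} and its corollary. Fix a formula $\varphi(Y)$ and a set $X$. All notions of computability are relative to $X$.

The plan is to list the sets of a model along a linear order, under names that can be used only once. Names of type~$0$ stand for witnesses to $\Sigma^1_2$-statements. Names of type~$1$ stand for initial segments of the list that satisfy $\varphi$. We look for a list that cannot be extended and in which no name of type~$1$ can be displaced by one of type~$0$. This combines the relative leftmost paths of Towsner~\cite{towsner} with the prioritized inductive definitions of Richter and Aczel~\cite{richter-aczel}. We will certify $\Pi^1_1$-statements by bounded searches along a chain. A similar idea underlies Marcone's proof that being $\mathsf{bqo}$ is $\Pi^1_2$-complete~\cite{marcone}, which is used in~\cite{fps}.

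Fix a universal $\Pi^1_1$-formula $\pi(e,Y,Z)$ in the normal form
\begin{equation*}
\neg\exists f\forall m\,\theta(e,Y[m],Z[m],f[m]),
\end{equation*}
where $\theta$ is computable. A function $f$ that refutes a statement in this form is called a counterexample. Arithmetical formulas are put into normal form via Skolem functions (see Lemma~V.1.4 of~\cite{simpson09}). So for a fixed arithmetical formula, any false instance has a counterexample that is computable from a fixed finite jump of its parameters.

A name of type~$0$ is a number $t=2\langle e,\vec s\rangle$ for a finite list $\vec s$ of numbers, which are said to be mentioned by $t$. A name of type~$1$ is a number $t=2s+1$, which mentions~$s$. We view any set $W$ as a code for a set $J(W)\subseteq\mathbb N$ and a sequence of columns $(W)_s\subseteq\mathbb N$. Each name makes a claim about $W$:
\begin{itemize}
\item $t=2\langle e,\vec s\rangle$ claims $\pi(e,(W)_t,\bigoplus_{s\in\vec s}(W)_s)$,
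\item $t=2s+1$ claims that $(W)_t$ is a code for the $\omega$-model $\{(W)_r\mid r\in J(W)\}$ and that this model satisfies $\varphi((W)_s)$.
\end{itemize}
The second claim is arithmetical, as $\varphi$ is fixed, and we put it into normal form. Choose uniformly computable trees $K^t$ such that $f$ is a counterexample to the claim of $t$ about $W$ precisely if we have $(W[m],f[m])\in K^t$ for all $m$.

\begin{definition}
A state $x$ consists of a number $n(x)$ and a finite sequence of entries $(t,m,w,\sigma,a,b)$. Here $t$ is a name, $m,a,b$ are numbers, and $w\in2^{<\omega}$ and $\sigma\in\mathbb N^{<\omega}$ have the same positive length. We read $w$ as an initial segment of a set $W$. The following is required of each entry:
\begin{enumerate}[label=(S\arabic*)]
\item We have $t<n(x)$. The name $t$ occurs in no other entry, and all names that it mentions occur in earlier entries.
\item We have $\sigma_0=n(x)$, and no $\tau$ that is pointwise bounded by $\sigma$ satisfies $(w,\tau)\in K^t$.
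\item For each $s<m$, the string $w$ decides $s\in J(W)$, positively precisely if $s$ is the name of an earlier entry. If an earlier entry has name $s$ and string $w'$, then $w$ and $w'$ do not disagree about column $s$.
\end{enumerate}
Let $q(x)$ be the number $a$ or $b$ from the last entry, according to whether its name has type $0$ or $1$. Put $q(x)=0$ if there is no entry.

For states with $n(x)=n(x')$, we write $x\to x'$ if $x'$ arises from $x$ in one of two ways. Either we append an entry. Or we delete an entry with a name of type~$1$ and all later entries, and then append an entry that has a name of type~$0$ and the same numbers $a,b$ as the first deleted entry.

We write $x\rhd y$ if we have $n(x)<n(y)$, the names of $x$ form a subsequence of those of $y$, and the following holds whenever $(t,m,w,\sigma,a,b)$ and $(t,m',w',\sigma',a',b')$ are entries of $x$ and $y$ with the same name:
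\begin{enumerate}[label=(R\arabic*)]
\item We have $m<m'$ and $\sigma\sqsubseteq n(x)\cat\sigma'$, and $w'$ is a proper extension of $w$.
\item We have $a\leq a'<b\leq b'$, and each entry of $y$ before the one for $t$ has a fifth component $a''<a$.
\end{enumerate}
\end{definition}

Condition (R2) is responsible for the need for infinitely many labels. Its purpose becomes clear in the next proof.

\begin{lemma}[$\ACA$]
The states validate the assumptions of Proposition~\ref{prop:chains}.
\end{lemma}
\begin{proof}
For $x\rhd y$, all components of $x$ are bounded in terms of $y$, and we have $n(x)<n(y)$. So $\rhd$ is finitary. For (a), take the states $x^i$ with $n(x^i)=i$ and no entries. For (b), list the types of the names in $x$, pad with the digit $2$ up to length $n(x)$, and read the result as a ternary number $\rk(x)$.

For (c), it suffices to show that the step $y\to y'$ deletes no name of $x$. Assume that it does, and let $t$ be the last name of $x$, with entries as in (R2). Then the first deleted entry is the one for $t$ or an earlier one, and $q(y')$ is its fifth component. If it is an earlier one, we get $q(y')<a\leq q(x)$. Otherwise $t$ has type~$1$, so that we get $q(y')=a'<b=q(x)$. Both contradict $q(x)\leq q(y')$.
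\end{proof}

Consider a chain $c$ of states, and put $z_i=n(c_i)$. Let $I$ be the set of names that occur in some $c_i$. The orders of entries induce a linear order $\prec$ on $I$. Write $I_r=\{s\mid s\prec r\}$ for $r\in I$, as well as $I_\infty=I$. By (R1), the strings for $t\in I$ converge to a set $W^t$. Put $Y_t=(W^t)_t$. From (S3) and (R1) we get
\begin{equation}\label{eq:coherent}
J(W^t)=I_t\qquad\text{and}\qquad(W^t)_s=Y_s\quad\text{for }s\prec t.
\end{equation}
Let $R$ be the join of $I$, of $\prec$ and of the sets $W^t$.

Call a function $f$ small if there is an $i$ with $f(j)\leq z_{i+j}$ for all $j$. A statement in normal form is accepted if it has no small counterexample. By (S2) and (R1), any $\sigma$ in $c_i$ is an initial segment of $(z_i,z_{i+1},\ldots)$. Since $z$ is increasing, (S2) thus ensures that
\begin{equation}\label{eq:accepted}
\text{the claim of $t$ about $W^t$ is accepted for each $t\in I$.}
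\end{equation}

Suppose that a statement is not accepted. For large $i$, it has a lexicographically least counterexample $f_i$ with $f_i(j)\leq z_{i+j}$ for all $j$. These functions decrease weakly in the lexicographic order. So they converge pointwise to a counterexample, which we call canonical. Let $G$ be the join of the Turing jump of $R$ with the canonical counterexamples to all statements $\pi(e,Y_r,\bigoplus_{s\in\vec s}Y_s)$ that have names from $I$ and are not accepted.

The sets $R$ and $G$ and the notion of acceptance are arithmetical in $c$. Crucially, they do not change when $c$ is replaced by a tail. The same holds for the next notion.

\begin{definition}
An improvement for $c$ is a triple $(r,t,Y)$ with the following properties. Either we have $r=\infty$, or $r\in I$ has type~$1$ and $t$ has type~$0$. The name $t$ is not in $I_r$, but all names that it mentions are. The set $Y$ is computable from $G$. Finally, the claim of $t$ is accepted for the set $W$ with $J(W)=I_r$ and $(W)_t=Y$ and $(W)_s=Y_s$ for $s\in I_r$, whose other columns are empty.
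\end{definition}

Let $H$ be a finite jump of $R$ that computes counterexamples to all false $\Pi^0_2$-statements and all false claims of type~$1$ with parameters computable from $R$. The number of jumps depends on $\varphi$ only.

\begin{proposition}[$\ACA+\GAP$]\label{prop:maximal}
There is a chain of states that has no improvement and for which all functions computable from $H$ are small.
\end{proposition}
\begin{proof}
We specify the data for Proposition~\ref{prop:chains}. Properties are taken to be false when they refer to undefined objects.

Suppose that some $H$-computable function is not small for $c$. Then there is one that is strictly increasing with $f(0)>0$. Let $f$ be the one with least index, which is the same for all tails. Determine $j(c)$ by $f^{j(c)}(0)\leq z_0<f^{j(c)+1}(0)$. Our first two properties are `$z_1<f(z_0)$' and `$j(c)$ is even'.

Suppose that $c$ has an improvement. Choose one with the least code for $r,t$ and an index of $Y$, and let $W$ be the associated set. These objects are the same for all tails. Let $m(c)$ be the largest $m\leq z_0$ such that all elements of $I_r$ below $m$ occur in $c_0$. Let $L(c)$ be the least $L>z_0$ such that $W[L]$ decides $s\in J(W)$ for $s<m(c)$ and no $\tau$ bounded by $z[L]$ satisfies $(W[L],\tau)\in K^t$. This number exists by K\H{o}nig's lemma, as the claim of $t$ is accepted. Let $a(c)$ be the least number above the fifth components of all entries in $c_1$.

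The value $\nu(c)$ is defined if we have $t<z_0$ and $c_0$ contains the names that $t$ mentions, as well as $r$ in case $r\neq\infty$. It is obtained from $c_0$ by keeping the entries with names in $I_r$ and appending
\begin{equation*}
\bigl(t,m(c),W[L(c)],z[L(c)],a,b\bigr).
\end{equation*}
For $r\neq\infty$, the numbers $a,b$ are taken from the entry for $r$ in $c_0$. For $r=\infty$, we put $a=a(c)$ and $b=a(c^-)+1$. By construction, $\nu(c)$ satisfies (S1) to (S3), and we have $c_0\to\nu(c)$. Our remaining four properties are
\begin{equation}\label{eq:properties}
\nu(c)\text{ is defined},\quad m(c)<m(c^-),\quad L(c)<L(c^-),\quad a(c)\leq a(c^-).
\end{equation}

Now let $c$ be given by Proposition~\ref{prop:chains}. Assume first that the function $f$ is defined. If we had $f(z_i)\leq z_{i+1}$ for all $i$, we would get $f(i)\leq z_{i+1}$, so that $f$ would be small. Hence $z_{i+1}<f(z_i)$ holds for some $i$ and thus for all. It follows that $j(c^{-i})$ increases by at most one in each step. As it is unbounded, its parity cannot be constant. This contradiction shows that all $H$-computable functions are small.

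Next, assume that $c$ has an improvement. Each property in (\ref{eq:properties}) holds for some tail: $\nu$ is defined on all late tails, $m(c^{-i})$ and $L(c^{-i})$ are unbounded, and $a(c^{-i})$ cannot descend forever. So all four properties hold for all tails. We show $\nu(c)\rhd\nu(c^-)$, which contradicts the choice of $c$. For the old entries, (R1) and (R2) are inherited from $c_0\rhd c_1$. For the new entries, (R1) follows from (\ref{eq:properties}). If we have $r\neq\infty$, then (R2) is inherited from the entries for $r$. If we have $r=\infty$, it holds by the definition of $a(c)$ and because of $a(c)\leq a(c^-)\leq a(c^{-2})$.
\end{proof}

It remains to read off the model.

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
Take a chain as in Proposition~\ref{prop:maximal}. Put $\mathcal M_r=\{Y_s\mid s\in I_r\}$ and $\mathcal M=\mathcal M_\infty$. Let $r$ be $\infty$ or a name of type~$1$ in $I$, and let $Z=\bigoplus_{s\in\vec s}Y_s$ for a list $\vec s$ from $I_r$. We claim:
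\begin{equation}\label{eq:witness}
\parbox{0.8\textwidth}{if $\pi(e,Y,Z)$ is accepted for some $Y$ that is computable from $G$, then it is accepted for some $Y\in\mathcal M_r$.}
\end{equation}
Indeed, $t=2\langle e,\vec s\rangle$ must lie in $I_r$, as $(r,t,Y)$ would be an improvement otherwise. Then $Y_t$ is as required, by (\ref{eq:coherent}) and (\ref{eq:accepted}).

Since $H$-computable functions are small, a $\Pi^0_2$-statement about sets in $\mathcal M$ is accepted precisely if it is true. By (\ref{eq:witness}), a $\Pi^0_2$-formula with parameters from $\mathcal M\cup\{X\}$ thus has a solution in $\mathcal M$ whenever it has one that is computable from $G$. It follows that $\mathcal M$ contains $X$ and is closed under join, Turing reducibility and jump. So we have $\mathcal M\vDash\ACA$.

For $Y\in\mathcal M$ and $Z$ as above, we next show that $\pi(e,Y,Z)$ is accepted precisely if it holds in $\mathcal M$. If it is accepted, then $\mathcal M$ contains no counterexample, because all functions in $\mathcal M$ are small. If it is not accepted, then $G$ computes a counterexample. Being the graph of a counterexample is a $\Pi^0_2$-property, so that there is one in $\mathcal M$.

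Let $r\in I$ have type~$1$. Suppose that we have $\mathcal M\vDash\exists Y\psi(Y)$ for a $\Pi^1_1$-formula $\psi$ with parameters from $\mathcal M_r$. By (\ref{eq:witness}) and the previous paragraph, there is a $Y\in\mathcal M_r$ with $\mathcal M\vDash\psi(Y)$. The case of arithmetical $\psi$ shows that $\mathcal M_r$ and $\mathcal M$ agree on $\Sigma^1_1$-statements. The general case then shows that they agree on $\Sigma^1_2$-statements.

Finally, assume $\mathcal M\vDash\varphi(Y_s)$ with $s\in I$, and put $t=2s+1$. We must have $t\in I$. Otherwise $(\infty,t,Y)$ would be an improvement, for an $R$-computable code $Y$ of $\mathcal M$. The claim of $t$ about $W^t$ is accepted, and hence true by the choice of $H$. In view of (\ref{eq:coherent}), this means that $Y_t\in\mathcal M$ codes the model $\mathcal M_t\ni Y_s$ and that we have $\mathcal M_t\vDash\varphi(Y_s)$. We have just seen that $\mathcal M_t$ is a $\beta_2$-model from the viewpoint of $\mathcal M$. So $\mathcal M$ satisfies $\RFN(\varphi)$.
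\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unprovable}]
Finitely many instances $\RFN(\varphi_i)$ follow from a single one over $\ACA$. To see this, let $\varphi(Y)$ say that a finite axiomatization of $\ACA$ holds and that $Y$ codes a pair $(i,Z)$ with $\varphi_i(Z)$. So any theorem of $\RFN_0$ is provable in some theory $\mathsf T=\ACA+\RFN(\varphi)$, which we may take to contain $\mathsf{ATR}_0$. Given $\GAP$, each set lies in an $\omega$-model of $\mathsf T$. Hence the $\Pi^1_2$-theorems of $\mathsf T$ follow from $\GAP$. If $\mathsf T$ did prove $\GAP$, it would prove that it has an $\omega$-model, and thus that it is consistent. Since $\mathsf T$ is true, by the L\"owenheim-Skolem theorem, this contradicts G\"odel's second incompleteness theorem.
\end{proof}

\begin{remark}
We have not determined the exact strength of $\GAP$. The quantifier complexity in the definition of positions grows with their length, so that the argument of Section~\ref{sect:arrays} cannot be formalized in second-order arithmetic as it stands. It is open whether full second-order arithmetic proves $\GAP$. We also leave open whether Theorem~\ref{thm:strength} remains valid when the label $\omega$ is omitted.
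\end{remark}

\begin{thebibliography}{99}

\bibitem{chopra}
Alakh Dhruv Chopra, \emph{$\mathsf{ATR}_0$ does not prove Fra\"iss\'e's conjecture}, 2026, arXiv:2612.47880.

\bibitem{ems}
Fons van Engelen, Arnold Miller, and John Steel, \emph{Rigid Borel sets and better quasiorder theory}, Logic and Combinatorics, Contemporary Mathematics, vol.~65, 1987, pp.~199--222.

\bibitem{freund-kf}
Anton Freund, \emph{Reverse mathematics of a uniform Kruskal-Friedman theorem}, 2021, arXiv:2112.08727.

\bibitem{freund-I}
Anton Freund, \emph{Fra\"iss\'e's conjecture, partial impredicativity and well-ordering principles, part~I}, 2024, arXiv:2406.13485.

\bibitem{fkm}
Anton Freund, Katarzyna W. Kowalik, and Davide Manca, \emph{Fra\"iss\'e's conjecture, partial impredicativity and well-ordering principles, part~II}, 2026, arXiv:2609.12581.

\bibitem{fps}
Anton Freund, Fedor Pakhomov, and Giovanni Sold\`a, \emph{The logical strength of minimal bad arrays}, 2023, arXiv:2304.00278.

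\bibitem{frs}
Harvey Friedman, Neil Robertson, and Paul Seymour, \emph{The metamathematics of the graph minor theorem}, Logic and Combinatorics, Contemporary Mathematics, vol.~65, 1987, pp.~229--261.

\bibitem{gordeev}
Lev Gordeev, \emph{Generalizations of the Kruskal-Friedman theorems}, The Journal of Symbolic Logic \textbf{55} (1990), 157--181.

\bibitem{grigorieff}
Serge Grigorieff, \emph{Combinatorics on ideals and forcing}, Annals of Mathematical Logic \textbf{3} (1971), 363--394.

\bibitem{kriz}
Igor \Kriz, \emph{Well-quasiordering finite trees with gap-condition. Proof of Harvey Friedman's conjecture}, Annals of Mathematics \textbf{130} (1989), 215--226.

\bibitem{laver71}
Richard Laver, \emph{On Fra\"iss\'e's order type conjecture}, Annals of Mathematics \textbf{93} (1971), 89--111.

\bibitem{laver78}
Richard Laver, \emph{Better-quasi-orderings and a class of trees}, Studies in Foundations and Combinatorics, Academic Press, 1978, pp.~31--48.

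\bibitem{marcone}
Alberto Marcone, \emph{The set of better quasi orderings is $\Pi^1_2$-complete}, Mathematical Logic Quarterly \textbf{41} (1995), 373--383.

\bibitem{mathias}
Adrian Mathias, \emph{Happy families}, Annals of Mathematical Logic \textbf{12} (1977), 59--111.

\bibitem{montalban}
Antonio Montalb\'an, \emph{Fra\"iss\'e's conjecture in $\Pi^1_1$-comprehension}, Journal of Mathematical Logic \textbf{17} (2017), article no.~1750006.

\bibitem{nw65}
Crispin St.~J.~A. Nash-Williams, \emph{On well-quasi-ordering infinite trees}, Proceedings of the Cambridge Philosophical Society \textbf{61} (1965), 697--720.

\bibitem{nw68}
Crispin St.~J.~A. Nash-Williams, \emph{On better-quasi-ordering transfinite sequences}, Proceedings of the Cambridge Philosophical Society \textbf{64} (1968), 273--290.

\bibitem{ogawa}
Mizuhito Ogawa, \emph{Simple gap termination for term graph rewriting systems}, RIMS K\^oky\^uroku \textbf{918} (1995), 99--108.

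\bibitem{pakhomov-solda}
Fedor Pakhomov and Giovanni Sold\`a, \emph{Generalized Higman's theorem and iterated ideals}, 2025, arXiv:2512.07685.

\bibitem{richter-aczel}
Wayne Richter and Peter Aczel, \emph{Inductive definitions and reflecting properties of admissible ordinals}, Generalized Recursion Theory, North-Holland, 1974, pp.~301--381.

\bibitem{simpson85}
Stephen Simpson, \emph{Nonprovability of certain combinatorial properties of finite trees}, Harvey Friedman's Research on the Foundations of Mathematics, North-Holland, 1985, pp.~87--117.

\bibitem{simpson09}
Stephen Simpson, \emph{Subsystems of second order arithmetic}, second ed., Cambridge University Press, 2009.

\bibitem{suzuki-yokoyama}
Yudai Suzuki and Keita Yokoyama, \emph{On the $\Pi^1_2$-consequences of $\Pi^1_1\text{-}\mathsf{CA}_0$}, 2024, arXiv:2402.07136.

\bibitem{thomas}
Robin Thomas, \emph{Well-quasi-ordering infinite graphs with forbidden finite planar minor}, Transactions of the American Mathematical Society \textbf{312} (1989), 279--313.

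\bibitem{tv}
Stevo Todor\v{c}evi\'c and Zolt\'an Vidny\'anszky, \emph{A complexity problem for Borel graphs}, Inventiones Mathematicae \textbf{226} (2021), 225--249.

\bibitem{towsner}
Henry Towsner, \emph{Partial impredicativity in reverse mathematics}, The Journal of Symbolic Logic \textbf{78} (2013), 459--488.

\end{thebibliography}

\end{document}
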